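\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\res}{{\rm Res}(H)}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cM}{{\mathcal M}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\bA}{{\mathbf A}}
\newcommand{\bB}{{\mathbf B}}
\newcommand{\bC}{{\mathbf C}}
\newcommand{\bL}{{\mathbf L}}
\newcommand{\bS}{{\mathbf S}}
\newcommand{\bZ}{{\mathbf Z}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{defi}{Definition}
\theoremstyle{definition}
\newtheorem*{rem}{Remark}
\newtheorem*{rems}{Remarks}
\numberwithin{equation}{section}

\title[Completeness of resonant states in the plane]
{Completeness of Resonant States\\ for planar scatterers of arbitrary shape}
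\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $H$ be a Schr\"odinger operator $-\Delta+V$ or a dielectric operator $-\rho^{-1}\Delta$ in the plane. The perturbation is real, bounded, supported in a smooth bounded set $\overline\Omega$, and of definite sign near $\partial\Omega$. We prove that the resonant states attached to the resonances of the fourth quadrant, together with their complex conjugates, span a dense subspace of $L^2(\Omega)$. This remains true if the resonances in any disc are discarded. No symmetry, convexity, connectedness or non-trapping condition is imposed. The proof compares a perturbation determinant with the product of the large singular values of a compact operator. The two agree to leading order on the imaginary axis, and a commutator identity coming from the Euclidean group shows that they separate only quadratically in the angle.
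\end{abstract}

\maketitle

\section{Introduction}

Let $\Omega\subset\R^2$ be a non-empty bounded open set with $C^\infty$ boundary $\Gamma$, and let
$$H:=\rho^{-1}(-\Delta+V),$$
where $V,\rho\in L^\infty(\R^2;\R)$, $\inf\rho>0$, and $V=0$, $\rho=1$ outside $\Omega$. With domain $H^2(\R^2)$, this operator is self-adjoint and bounded from below in $L^2(\R^2,\rho\,dx)$. We treat two cases together. In the Schr\"odinger case $\rho\equiv1$, and we put $w:=V$. In the dielectric case $V\equiv0$, and we put $w:=\rho-1$.

For $x\in\Omega$ write $d(x):=\dist(x,\Gamma)$. Our only further hypothesis is that there are a sign $J=\pm1$ and $\delta_0>0$ such that
\begin{equation}\label{sign}
\operatorname{ess\,inf}\{Jw(x);\ \delta<d(x)<\delta_0\}>0\quad\text{for every }\delta\in\,]0,\delta_0[.
\end{equation}
Thus $w$ may jump at $\Gamma$ or vanish there to infinite order, and it is arbitrary further inside. Examples are all continuous potentials which are positive in $\Omega$ and vanish elsewhere, and all finite arrays of dielectric rods of index greater than one with smooth cross sections.

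The cut-off resolvent of $H$ at the energy $\lambda^2$ continues meromorphically through the positive half-axis. Its poles are the resonances, and the ranges of its singular parts consist of the resonant states, also called Gamow states or quasinormal modes. The completeness problem asks whether these states suffice to approximate every function inside the scatterer.

In dimension one the question goes back to Regge \cite{Re} and has an extensive theory (see \cite{Pa}, \cite{Hr}, \cite{LLY}). Spherical resonators reduce to that case \cite{LPa}. In optics, completeness is widely taken for granted for other shapes. The review \cite[Sections 2.3--2.4]{SWZML}, which discusses the stronger property of a convergent pole expansion, lists proofs for slabs and spheres and points out that none is available for general geometries. In the plane even the expected answer is unclear, since pole expansions must be supplemented by an integral along a branch cut \cite{DLM}. For strictly convex transparent obstacles much is known about the location of the resonances (\cite{CPV}, \cite{Ga}), but that analysis depends on the convexity.

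The purpose of this article is to solve the completeness problem in the plane for all smooth shapes. Under \eqref{sign}, we show that the resonant states with $-\pi/2<\arg\lambda<0$ and $|\lambda|\geq r$, together with their complex conjugates, span a dense subspace of $L^2(\Omega)$, however large $r$ is. We know of no earlier result of this kind for a prescribed non-radial potential, or for a prescribed non-dispersive body of general shape.

The method is taken from the work of Bony, Bruneau and Raikov \cite{BBR} on resonances near the Landau levels. There the continued Birman--Schwinger operator has a large part $iJB_q/k$, with $B_q$ a positive Toeplitz operator. The factor $i$ gives invertibility along a ray, the large eigenvalues of $B_q$ measure the size of the determinant, and the Jensen inequality carries the information off the ray. We apply this scheme at $\lambda=\infty$, the ray being the negative imaginary axis.

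Following Keldysh \cite{Ke}, completeness is then a matter of the Phragm\'en--Lindel\"of principle in a quadrant. The resolvent is known only to grow with order two, which is exactly critical for a quadrant, so a factor $e^{ic\lambda^2}$ has to be excluded. This is the main difficulty, and we overcome it by using the invariance of the free resolvent under Euclidean motions.

Here is the plan. Section 2 defines the resonant states and reduces the continued resolvent to an operator on $\Gamma$. In Section 3 we estimate the variation of the singular values of that operator (see Proposition \ref{second}). In Section 4 the hypothesis \eqref{sign} gives a sharp lower bound for the determinant, and then a resolvent estimate near the imaginary axis (see Theorem \ref{thmR}). Completeness is proved in Section 5 (see Theorem \ref{thmC}).

\section{Resonances and resonant states}

We denote by $s_1(A)\geq s_2(A)\geq\dots$ the singular values of a compact operator, by $\|A\|_2$ its Hilbert--Schmidt norm, and by $A^t$ its transpose for the bilinear pairing of $L^2$. If $A$ is of trace class and $I+A$ is invertible, then (see \cite[Theorem V.5.1]{GK})
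\begin{equation}\label{GK}
|\det(I+A)|\,\max\big(1,\|(I+A)^{-1}\|\big)\leq\prod_j\big(1+s_j(A)\big).
\end{equation}

Let $R_0(\lambda)$, $\lambda\in\C\,\setminus\,]-\infty,0]$, be the compact operator on $L^2(\Omega)$ with kernel $\frac i4H_0^{(1)}(\lambda|x-y|)$. Put
$$q:=V-\lambda^2(\rho-1),\qquad R(\lambda):=R_0(\lambda)\big(I+qR_0(\lambda)\big)^{-1}.$$
For $\Im\lambda>0$ we have $R(\lambda)={\bf 1}_\Omega(H-\lambda^2)^{-1}\rho^{-1}{\bf 1}_\Omega$, and hence
\begin{equation}\label{phys}
\|R(\lambda)\|\leq C\dist\big(\lambda^2,{\rm sp}(H)\big)^{-1},\qquad\Im\lambda>0.
\end{equation}
By the analytic Fredholm theorem, $R$ is meromorphic in $\C\,\setminus\,]-\infty,0]$ with singular parts of finite rank. It has no pole on $]0,+\infty[$, by Rellich's uniqueness theorem and unique continuation. By analytic continuation, $R(\lambda)^t=R(\lambda)$ and
\begin{equation}\label{eq}
(-\Delta+V-\lambda^2\rho)R(\lambda)f=f\quad\text{in }\Omega.
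\end{equation}

\begin{defi}
We denote by $\res$ the set of poles of $R$ with $-\pi/2<\arg\lambda<0$. For $\lambda_0\in\res$, the space $\cE(\lambda_0)\subset L^2(\Omega)$ of (generalized) resonant states is the sum of the ranges of the coefficients of the singular part of $R$ at $\lambda_0$.
\end{defi}

The complex conjugates of these states belong to the mirror resonances $-\overline{\lambda_0}$, which are reached by continuation through the negative half-axis.

In the lower half-plane we write $\lambda=-ik$ with $\Re k>0$. The connection formula for Hankel functions shows that $R_0(-ik)-R_0(ik)$ has the kernel $\frac i2I_0(k|x-y|)$, where
\begin{equation}\label{plane}
I_0(k|x-y|)=\frac1{2\pi}\int_{S^1}e^{k\omega\cdot x}\,e^{-k\omega\cdot y}\,d\omega .
\end{equation}
Let $T(k)=T(k)^t$ be the operator on $L^2(\Gamma)$ with the kernel \eqref{plane}, and set
$$\Phi(k):=\tfrac12\ln\det\big(I+T(k)^*T(k)\big).$$

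\begin{lem}\label{sv}
For $|k|\geq1$, the operators with kernel \eqref{plane} on $L^2(\Gamma)$ and on $L^2(\Omega)$ satisfy $s_j\leq e^{C|k|-j}$. In particular, at most $C|k|$ of the $s_j(T)$ exceed $1$, and
\begin{equation}\label{Phi}
\Phi(k)=\sum_j\ln^+s_j(T(k))+\cO(|k|)=\cO(|k|^2).
\end{equation}
\end{lem}

\begin{proof}
Write $\omega=(\cos\theta,\sin\theta)$ and shift $\theta$ by $\pm i$. For bounded $x$, the $n$-th Fourier coefficient of $e^{\pm k\omega\cdot x}$ is then at most $e^{C|k|-|n|}$. By Parseval's formula, \eqref{plane} is a sum over $n\in{\mathbb Z}$ of kernels of rank one bounded by $e^{2C|k|-2|n|}$. The lemma follows by truncating this sum.
\end{proof}

Let $E(k):L^2(\Gamma)\to L^2(\Omega)$ be the Poisson operator: $u=E(k)g$ solves $\Delta u=k^2u$ in $\Omega$ with $u|_\Gamma=g$. It is holomorphic for $\Re k>0$, and uniformly bounded for $|k|\geq1$, $|\arg k|\leq\theta<\pi/2$. With $G:=R(ik)$ and $q=V+k^2(\rho-1)$, define
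$$B(k):=\tfrac12E^t(q-qGq)E,\qquad D(k):=\det\big(I+iB(k)T(k)\big).$$

\begin{prop}\label{reduc}
Let $\theta<\pi/2$. For $|\arg k|\leq\theta$ and $|k|$ large, $B$ and $D$ are holomorphic and $\|B\|\leq C|k|^2$. Wherever $D(k)\neq0$, we have
\begin{equation}\label{formula}
R(-ik)=G+\tfrac i2(I-Gq)E\;T(I+iBT)^{-1}E^t(I-qG),
\end{equation}
\begin{equation}\label{upper}
\ln|D(k)|+\ln^+\|R(-ik)\|\leq\Phi(k)+C|k|\ln|k|.
\end{equation}
\end{prop}

\begin{proof}
By \eqref{phys}, $\|G\|\leq C|k|^{-2}$. Hence $Gq$ and $qG$ are uniformly bounded, and $\|B\|\leq C|k|^2$. The kernel \eqref{plane} solves $\Delta u=k^2u$ in each variable, so
$$Y:=R_0(-ik)-R_0(ik)=\tfrac i2ETE^t.$$
Since $(I+qR_0(ik))^{-1}=I-qG$ and $(I+R_0(ik)q)^{-1}=I-Gq$, we find
$$R(-ik)-G=(I-Gq)\,Y\big(I+qR_0(-ik)\big)^{-1},$$
$$I+qR_0(-ik)=\big(I+qR_0(ik)\big)\big(I+(q-qGq)Y\big).$$
These two identities give \eqref{formula}. By Lemma \ref{sv}, $\|T\|\leq e^{C|k|}$ and
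$$\sum_j\ln\big(1+C|k|^2s_j(T)\big)\leq\Phi(k)+C'|k|\ln|k|.$$
Now \eqref{upper} follows from \eqref{GK} and \eqref{formula}.
\end{proof}

To avoid exceptional sets around the poles we average along rays. Fix $0\leq\chi\in C_0^\infty(]1,2[)$ with $\int\chi(t)\,dt/t=1$, and put
$$\cM v(\lambda):=\int\chi(t)\,v(t\lambda)\,\frac{dt}t,\qquad N:=\cM\ln^+\|R\|.$$
The operator $\cM$ preserves subharmonicity. We use the Jensen inequality in the following form.

\begin{lem}\label{jensen}
Let $g$ be holomorphic in $\{|\lambda|>r_0,\ \alpha<\arg\lambda<\beta\}$. Suppose that $\ln|g|\leq C|\lambda|^p$ in this sector, and that $\ln|g|\geq-C|\lambda|^p$ on one of its rays. Then
$$\int_1^2\big|\ln|g(t\lambda)|\big|\,dt=\cO(|\lambda|^p),\qquad|\lambda|\to\infty,$$
uniformly in every closed subsector.
\end{lem}

\begin{proof}
For large $r$, the subharmonic functions $v_r(z)=r^{-p}\ln|g(rz)|$ on $\{1/2<|z|<3,\ \alpha<\arg z<\beta\}$ are uniformly bounded from above, and bounded from below at a fixed point. They are therefore bounded in $L^1_{\rm loc}$ (see \cite[Theorem 4.1.9]{Ho}), and the measures $\Delta v_r$ have locally bounded mass. On a relatively compact subdomain, $v_r$ is thus the sum of a uniformly bounded harmonic function and the logarithmic potential of a measure of bounded mass. Finally, the integral of $\big|\ln|z-a|\big|$ over a unit segment is bounded, locally uniformly in $a$.
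\end{proof}

Near the positive half-axis a rough estimate will be enough.

\begin{prop}\label{rough}
We have $N(\lambda)=\cO(|\lambda|^3)$ as $|\lambda|\to\infty$, $|\arg\lambda|\leq\pi/4$.
\end{prop}

\begin{proof}
Let $A=qR_0(\lambda)$, $|\lambda|\geq1$. Since $|H_0^{(1)}(z)|\leq C|z|^{-1/2}$ for $\Im z\geq0$, we have $\|A\|_2^2\leq C|\lambda|^3$ when $\Im\lambda\geq0$. When $\Im\lambda<0$, $A$ is the sum of an operator with this bound and an operator with $s_j\leq e^{C|\lambda|-j}$, by Lemma \ref{sv}. The inequality $\ln(1+(a+b)^3)\leq C(a^2+\ln(1+b))$, $a,b\geq0$, and the inequalities of Ky Fan and Horn give in both cases
$$\sum_j\ln\big(1+s_j(A^3)\big)\leq C|\lambda|^3.$$
Put $g=\det(I+A^3)$. As $R=R_0(I-A+A^2)(I+A^3)^{-1}$, estimate \eqref{GK} yields
$$\ln|g|+\ln^+\|R\|\leq C|\lambda|^3.$$

For $\lambda=i\sigma$ with $\sigma$ large, $0\leq R_0\leq\sigma^{-2}$ and $q\geq-(1-c)\sigma^2$ with $0<c<1$. The eigenvalues of $A$ are then real and not smaller than $-1+c$. Hence $\ln|g(i\sigma)|\geq-C\|A\|_2^2\geq-C\sigma^3$, and Lemma \ref{jensen} applies to $g$.
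\end{proof}

\section{Singular values near the imaginary axis}

In this section $k=\sigma+i\tau$, $|\arg k|\leq\pi/4$, and $h:=|k|^{-1}$ is small. Thus $\lambda=-ik$ lies in a sector around the negative imaginary axis. Only the geometry of $\Gamma$ is involved here.

\begin{prop}\label{second}
We have $|\partial_\sigma\Phi|\leq C|k|$ and $|\partial_\tau^2\Phi|\leq C$. Consequently, for $r$ large,
\begin{equation}\label{nokink}
\Phi(re^{i\varphi})\leq\Phi(r)+C\varphi^2r^2,\qquad|\varphi|\leq\pi/4.
\end{equation}
\end{prop}

What matters in \eqref{nokink} is the factor $\varphi^2$. A factor $|\varphi|$ would be of no use in Section 5. The proof occupies the rest of this section.

Let $\Psi^m$ be the class of semiclassical pseudodifferential operators of order $m$ on $\Gamma$, and $H^m_h$ the semiclassical Sobolev spaces (see \cite[Chapter 14]{Zw}). Membership in $\Psi^m$ is understood uniformly in $k$. Let $s$ be the arc length, $e$ the unit tangent and $\nu$ the outer unit normal. The Dirichlet problem for $\Delta-k^2$ is elliptic with parameter in closed subsectors of $\{\Re k>0\}$. It is classical that in such a sector its Dirichlet-to-Neumann map $\Lambda(k)$ satisfies $h\Lambda\in\Psi^1$, with principal symbol $(\xi^2+h^2k^2)^{1/2}$ (see \cite{Gr}, \cite{Vo}).

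To a complex vector field $X$ on $\R^2$ we attach the operator
$$L_X:=k^{-1}\big((X\cdot e)\,\partial_s+(X\cdot\nu)\Lambda(k)\big)\in\Psi^1 .$$
If $u\in C^\infty(\overline\Omega)$ and $\Delta u=k^2u$, then $L_X(u|_\Gamma)=k^{-1}(Xu)|_\Gamma$. By Cauchy's estimates, $\partial_kL_X\in h\Psi^1$. We need four vector fields:
$$X_\pm=\partial_1\pm i\partial_2,\qquad X_1=x_1\partial_2-x_2\partial_1,\qquad X_0=x_1\partial_1+x_2\partial_2 .$$
The kernel \eqref{plane} is invariant under Euclidean motions, and dilating both variables amounts to dilating $k$. Therefore
\begin{equation}\label{inter}
L_XT+TL_X^t=0\quad(X=X_\pm,X_1),\qquad L_{X_0}T+TL_{X_0}^t=\partial_kT .
\end{equation}

Put $Z_\pm:=L_{X_\pm}$, so that $Z_+Z_-=Z_-Z_+=I$ on smooth functions. On $L^2(\Gamma)\oplus L^2(\Gamma)$ introduce the block-diagonal operators
$$\bL_X:=(-L_X^t)\oplus L_X,\qquad\bZ_\pm:=\bL_{X_\pm}.$$
In each block, the principal symbol of $\bL_X$ is $X(x)\cdot\zeta$, where
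\begin{equation}\label{zeta}
\zeta=(hk)^{-1}\big(i\xi\,e\mp(\xi^2+h^2k^2)^{1/2}\,\nu\big),\qquad\zeta_1^2+\zeta_2^2=1 .
\end{equation}
The upper sign belongs to the first block. The symbols $z_\pm=\zeta_1\pm i\zeta_2$ of $\bZ_\pm$ satisfy
\begin{equation}\label{ell}
z_+z_-=1,\qquad|z_+|^2+|z_-|^2=2|\zeta|^2\geq c(1+\xi^2).
\end{equation}

Let $\Pi$ be the orthogonal projection onto the graph $\{(g,Tg)\}$ of $T$, let $\Pi^\perp=I-\Pi$, and put $K:=\Pi-(I\oplus0)$. Explicitly,
\begin{equation}\label{K}
K=\begin{pmatrix}-T^*T(I+T^*T)^{-1}&(I+T^*T)^{-1}T^*\\ T(I+T^*T)^{-1}&TT^*(I+TT^*)^{-1}\end{pmatrix}.
\end{equation}
The kernel of $K$ is smooth, and $[\Pi,\bS]=[K,\bS]$ for every block-diagonal $\bS$. This justifies all the manipulations of traces below.

\begin{lem}\label{trace}
We have $\|K\|_2^2=\cO(h^{-1})$, and $\tr(K\bS)=\cO(h^{-1})$ for every block-diagonal $\bS\in\Psi^1$.
\end{lem}

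\begin{proof}
Write $s_j=s_j(T)$. Then $\|K\|_2^2=2\sum s_j^2/(1+s_j^2)=\cO(h^{-1})$ by Lemma \ref{sv}. Let $u_j$ be orthonormal eigenfunctions of $TT^*$ for the non-zero eigenvalues $s_j^2$. Their conjugates are eigenfunctions of $T^*T$, because $T^t=T$. By \eqref{K}, it suffices to prove
\begin{equation}\label{sum}
\sum_j\frac{s_j^2}{1+s_j^2}\,\|u_j\|_{H^1_h}=\cO(h^{-1}).
\end{equation}
Choose $C_0$ with $\|T\|_{L^2\to H^1_h}\leq e^{C_0/h}$. The $j$-th term of \eqref{sum} is at most $s_je^{C_0/h}$. By Lemma \ref{sv}, the terms with $s_j\leq e^{-C_0/h}$ contribute $\cO(h^{-1})$, and there are only $\cO(h^{-1})$ other terms. We shall show that $\|u_j\|_{H^1_h}\leq C$ for each of these.

Fix such a $j$, and put $v_n=Z_+^nu_j$, $a_n=\|v_n\|>0$, $n\in{\mathbb Z}$. The kernel of $Z_+^nT$ is obtained by inserting the unimodular factor $(\omega_1+i\omega_2)^n$ in \eqref{plane}. Since $u_j=Tg$ with $\|g\|\leq e^{C_0/h}$, we get
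\begin{equation}\label{an}
a_0=1,\qquad a_n\leq e^{C/h}\quad\text{for all }n.
\end{equation}
By \eqref{ell}, $\|v_n\|_{H^1_h}\leq C(a_{n+1}+a_{n-1})$. As $[Z_+,Z_+^*]\in h\Psi^1$, it follows that
$$a_n^4=|\langle v_{n-1},Z_+^*v_n\rangle|^2\leq a_{n-1}^2\big(a_{n+1}^2+C_1h\,a_n(a_{n+1}+a_{n-1})\big).$$
In terms of $b_n=a_{n+1}/a_n$, this reads
$$b_{n-1}^2\leq b_n^2+C_1h\,(b_n+1/b_{n-1}).$$
If $b_{n-1}\geq2$ and $h$ is small, we deduce first $b_n\geq1$, and then $b_n\geq e^{-C_1h}b_{n-1}$. Hence, if $b_0\geq2e^{C_1}$, induction gives $b_n\geq e^{-C_1}b_0$ for $0\leq n\leq1/h$. By \eqref{an}, this forces $b_0\leq C$. Thus $\|Z_+u_j\|\leq C$. The same argument gives $\|Z_-u_j\|\leq C$, and so $\|u_j\|_{H^1_h}\leq C$.
\end{proof}

\begin{lem}\label{BS}
For $X=X_\pm,X_1$, we have $\|[\Pi,\bL_X]\|_2=\|[\Pi,\bL_X^*]\|_2=\cO(1)$.
\end{lem}

\begin{proof}
By \eqref{inter}, $\bL=\bL_X$ maps the smooth elements of the graph of $T$ into that graph. Thus $\Pi^\perp\bL\Pi=0$ and $[\Pi,\bL]=\Pi\bL\Pi^\perp$. Consequently
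\begin{equation}\label{BSid}
\|[\Pi,\bL]\|_2^2=\tr\big([\Pi,\bL]\bL^*\big)=\tr\big([K,\bL]\bL^*\big)=\tr\big(K[\bL,\bL^*]\big).
\end{equation}
Since $[\bL,\bL^*]\in h\Psi^1$ is block-diagonal, Lemma \ref{trace} gives the bound.
\end{proof}

\begin{rem}
Trace computations such as \eqref{BSid} for invariant subspaces are familiar from the theorem of Berger and Shaw on hyponormal operators \cite{BS}. Their use for the continued resolvent, and the next lemma, appear to be new.
\end{rem}

The generator of dilations does not preserve the graph. Its imaginary part, however, can be expressed through the generators which do. Write $\bL_{X_0}=\bC+i\bA$ with $\bC$ and $\bA$ formally self-adjoint.

\begin{lem}\label{A}
We have $\|[\Pi,\bA]\|_2=\cO(1)$.
\end{lem}

\begin{proof}
In either block, let $a=x\cdot\zeta$ and $\ell=x_1\zeta_2-x_2\zeta_1$ be the symbols of $\bL_{X_0}$ and $\bL_{X_1}$. Put $p=(x_1-ix_2)z_+$. Since $x$ is real and $z_+z_-=1$,
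$$a+i\ell=p,\qquad a-i\ell=(x_1+ix_2)z_-=|z_-|^2\,\overline p .$$
Hence $2\Im a=(1-|z_-|^2)\Im p$ and $2\Re\ell=(1+|z_-|^2)\Im p$, which gives
$$\big(2+|z_+|^2+|z_-|^2\big)\Im a=\big(|z_+|^2-|z_-|^2\big)\Re\ell .$$
Set
$$Q=2+\bZ_+^*\bZ_++\bZ_-^*\bZ_-,\qquad Q'=\bZ_+^*\bZ_+-\bZ_-^*\bZ_-,\qquad\bB=\tfrac12(\bL_{X_1}+\bL_{X_1}^*).$$
The identity between the symbols means that $Q\bA=Q'\bB+h\bS$, with $\bS\in\Psi^2$ block-diagonal. Commuting with $\Pi$, we obtain
\begin{equation}\label{comm}
Q[\Pi,\bA]=-[\Pi,Q]\bA+[\Pi,Q']\bB+Q'[\Pi,\bB]+h[K,\bS].
\end{equation}
Expand $[\Pi,Q]$ and $[\Pi,Q']$ by the Leibniz rule. By Lemmas \ref{trace} and \ref{BS}, the right-hand side of \eqref{comm} becomes a finite sum of terms $S_1YS_2$ with $\|Y\|_2\leq C$, $S_1\in\Psi^m$, $S_2\in\Psi^{2-m}$ and $m\in\{0,1,2\}$.

By \eqref{ell}, $Q$ is positive and elliptic of order two. Hence $Q^{-m/2}S_1$ and $S_2Q^{m/2-1}$ are uniformly bounded, and
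$$Q[\Pi,\bA]=\sum_{m=0}^2Q^{m/2}\,Y_m\,Q^{1-m/2},\qquad\|Y_m\|_2\leq C.$$
Take matrix elements in an orthonormal basis of eigenfunctions of $Q$, with eigenvalues $\mu_i$. If $\mu_i\geq\mu_j$, we find $|[\Pi,\bA]_{ij}|\leq\sum_m|(Y_m)_{ij}|$. The other elements are controlled by these, because $[\Pi,\bA]$ is skew-adjoint. Summing the squares proves the lemma.
\end{proof}

\begin{proof}[Proof of Proposition \ref{second}]
Let a dot denote the derivative in $k$ in the direction $c$, where $c=1$ or $c=i$. By \eqref{inter} and \eqref{K},
$$\dot\Phi=\Re\tr\big((I+T^*T)^{-1}T^*\dot T\big)=\Re\big(c\,\tr(K\bL_{X_0})\big).$$
Thus $\partial_\sigma\Phi=\tr(K\bC)$ and $\partial_\tau\Phi=-\tr(K\bA)$. The first bound follows from Lemma \ref{trace}.

Let $\iota g=(g,Tg)$. By \eqref{inter}, $\dot\iota=c\,(\bL_{X_0}\iota+\iota L_{X_0}^t)$. Differentiating $\Pi\iota=\iota$, we get $\dot\Pi\,\Pi=c\,\Pi^\perp\bL_{X_0}\Pi$. Adding the adjoint, with $c=i$, gives
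$$\partial_\tau K=\partial_\tau\Pi=i[\bC,K]-\Pi^\perp\bA\Pi-\Pi\bA\Pi^\perp .$$
Therefore
$$\partial_\tau^2\Phi=\|[\Pi,\bA]\|_2^2-\tr\Big(K\big(\partial_\tau\bA+i[\bA,\bC]\big)\Big).$$
The operator $\partial_\tau\bA+i[\bA,\bC]$ is block-diagonal and lies in $h\Psi^1$. By Lemmas \ref{A} and \ref{trace}, both terms are bounded.

Finally, $T(\overline k)=\overline{T(k)}$, so $\Phi$ is even in $\tau$. Hence
$$\Phi(re^{i\varphi})\leq\Phi(r\cos\varphi)+Cr^2\sin^2\varphi\leq\Phi(r)+C'\varphi^2r^2 .\qedhere$$
\end{proof}

\section{Perturbations of definite sign near the boundary}

From now on \eqref{sign} is assumed. Decreasing $\delta_0$, we may suppose that $y-t\nu(y)$ lies in $\Omega$, at distance $t$ from $\Gamma$, for $y\in\Gamma$ and $0<t\leq\delta_0$. Until Theorem \ref{thmR}, $k=\sigma$ is real and large. Then $T$ and $B$ are real and self-adjoint, and so is $S:=|B|^{1/2}$.

We shall use an elementary decay estimate. Suppose that $\Delta u=Wu$ in the disc of centre $x$ and radius $\delta$, where $W$ is real and bounded, and $W\geq c\sigma^2$ with $c>0$. Then $\Delta|u|^2\geq2c\sigma^2|u|^2$. So $|u|^2$ is subharmonic, and its mean over the circle of radius $t$ is at least $I_0(\sqrt{2c}\,\sigma t)|u(x)|^2$. It follows that
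\begin{equation}\label{decay}
|u(x)|\leq C_\delta\,e^{-c'\delta\sigma}\,\|u\|_{L^2(\{|y-x|<\delta\})}.
\end{equation}

\begin{lem}\label{pos}
For $\sigma$ large, $B=JS^2$. Moreover, for each $\delta\in\,]0,\delta_0/2[$,
\begin{equation}\label{collar}
\sup\{|Eg(x)|;\ \delta\leq d(x)\leq\delta_0/2\}\leq C_\delta\|Sg\|,\qquad g\in L^2(\Gamma).
\end{equation}
\end{lem}

\begin{proof}
Let $u=Eg$, extended by zero. The operator $-\Delta+\sigma^2+q$ is positive, and $G$ is the restriction of its inverse to $\Omega$. Hence
$$2\langle Bg,g\rangle=\min_{v\in H^1(\R^2)}\int\big(|\nabla v|^2+\sigma^2|v|^2+q|u+v|^2\big)\,dx .$$
Taking $v=0$ gives an upper bound. Dropping the gradient and minimizing pointwise gives a lower bound:
\begin{equation}\label{two}
\int_\Omega\frac{q}{1+q/\sigma^2}\,|u|^2\,dx\leq2\langle Bg,g\rangle\leq\int_\Omega q\,|u|^2\,dx .
\end{equation}
Here $q=w$ or $q=\sigma^2w$, and $1+q/\sigma^2$ lies between two positive constants.

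By \eqref{decay}, the maximum principle for $|u|^2$, and \eqref{sign},
$$\sup_{d\geq\delta_0}|u|^2\leq Ce^{-c\sigma}\sup_{d=\delta_0/2}|u|^2\leq C'e^{-c\sigma}\int_{d<\delta_0}|w|\,|u|^2\,dx .$$
So in both integrals of \eqref{two}, the region $\{d\geq\delta_0\}$ contributes a negligible fraction of what the collar $\{d<\delta_0\}$ does. In the collar, $Jw=|w|$. Using the left inequality if $J=1$ and the right one if $J=-1$, we obtain
$$J\langle Bg,g\rangle\geq c\int_{d<\delta_0}|w|\,|u|^2\,dx .$$
This proves $JB\geq0$. Together with \eqref{sign} and \eqref{decay}, it also proves \eqref{collar}.
\end{proof}

Although $S$ is compact, it loses almost nothing on the relevant part of the range of $T$.

\begin{lem}\label{BM}
Let $\varepsilon,M>0$. For $\sigma\geq\sigma_0(\varepsilon,M)$ and all $g\in L^2(\Gamma)$,
$$\|Tg\|\leq\max\big(e^{\varepsilon\sigma}\|STg\|,\ e^{-M\sigma}\|g\|\big).$$
\end{lem}

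\begin{proof}
By \eqref{plane}, the function $u(x)=ETg(x)=\int_\Gamma I_0(\sigma|x-y|)g(y)\,ds(y)$ is entire on $\C^2$. For $y\in\Gamma$, the holomorphic function $t\mapsto u(y-t\nu(y))$ is bounded by $e^{C\sigma}\|g\|$ in the disc $|t|\leq\delta_0/2$. By \eqref{collar}, it is bounded by $C_\delta\|STg\|$ on the slit $[\delta,\delta_0/2]$.

Let $1-\eta$ be the harmonic measure of the slit, seen from $t=0$ in the slit disc. Then $\eta\to0$ as $\delta\to0$, and the two-constants theorem gives
$$\|Tg\|\leq C_\delta'\,\|STg\|^{1-\eta}\big(e^{C\sigma}\|g\|\big)^\eta .$$
If $\|g\|<e^{M\sigma}\|Tg\|$, it follows that $\|Tg\|\leq C_\delta''\,e^{(C+M)\sigma\eta/(1-\eta)}\|STg\|$. It remains to choose $\delta$ small.
\end{proof}

\begin{prop}\label{axis}
For $\sigma$ large, $|D(\sigma)|\geq1$. As $\sigma\to+\infty$,
\begin{equation}\label{lower}
\ln|D(\sigma)|\geq\Phi(\sigma)-o(\sigma^2),
\end{equation}
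\begin{equation}\label{onaxis}
\ln^+\|R(-i\sigma)\|=o(\sigma).
\end{equation}
\end{prop}

\begin{proof}
We have $D=\det(I+iJ\,STS)$ with $STS$ self-adjoint. Hence
$$|D|^2=\prod_j\big(1+s_j(STS)^2\big)\geq1 .$$

Fix $0<\varepsilon<1/4$, and let $P$ be the spectral projection of $|T|$ for $[e^{-\sigma},+\infty[$. Lemma \ref{BM} with $M=2$ gives $\|Sf\|\geq e^{-\varepsilon\sigma}\|f\|$ on the range of $P$. Therefore $s_j(SPTPS)\geq e^{-2\varepsilon\sigma}s_j(T)$ for $j\leq\operatorname{rank}P$. On the other hand, $\|ST(I-P)S\|\leq C\sigma^2e^{-\sigma}$. Thus
$$s_j(STS)\geq\tfrac12e^{-2\varepsilon\sigma}s_j(T)\quad\text{whenever }s_j(T)\geq1 .$$
There are at most $C\sigma$ such indices. By \eqref{Phi}, $\ln|D|\geq\Phi-C\varepsilon\sigma^2-C\sigma$, which is \eqref{lower}.

Next, put $F=T(I+iBT)^{-1}$. Since $STS$ is self-adjoint, the operator $SFS=STS(I+iJ\,STS)^{-1}$ has norm at most $1$. For the same reason,
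$$(I+iBT)^{-1}=I-iJS(I+iJ\,STS)^{-1}ST$$
has norm at most $e^{M\sigma}$ for some fixed $M$. Lemma \ref{BM}, applied to $g=(I+iBT)^{-1}f$, gives
$$\|Ff\|\leq e^{\varepsilon\sigma}\|SFf\|+\|f\|.$$
Replacing $f$ by $Sf$, we get $\|FS\|\leq e^{\varepsilon\sigma}+C\sigma$. As $F^t=F$, the operator $SF=(FS)^t$ has the same norm. The last display then yields $\|F\|\leq e^{3\varepsilon\sigma}$ for $\sigma$ large, and \eqref{onaxis} follows from \eqref{formula}.
\end{proof}

\begin{rem}
The definiteness of the scattering operator at imaginary frequencies was discovered by Lax and Phillips \cite{LP}. In even dimensions, the resulting product formula for $|D|$ was used by Christiansen \cite{Ch} to show that the resonance counting function has maximal order. Here we need the sharp form \eqref{lower}, which matches the upper bound \eqref{upper}.
\end{rem}

\begin{thm}\label{thmR} {\bf Resolvent estimate near the imaginary axis.}
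Assume \eqref{sign}. For every $\theta<\pi/2$ we have $N(-ire^{i\varphi})=\cO(r^2)$ as $r\to\infty$, uniformly for $|\varphi|\leq\theta$. Moreover, there is $C>0$ such that
\begin{equation}\label{main}
\limsup_{r\to\infty}\ r^{-2}N(-ire^{i\varphi})\leq C\varphi^2,\qquad|\varphi|\leq\pi/8 .
\end{equation}
\end{thm}

\begin{proof}
By \eqref{upper}, \eqref{Phi} and $|D(\sigma)|\geq1$, Lemma \ref{jensen} applies to $D$ with $p=2$. Combined with \eqref{upper}, it gives the first assertion.

The function $m(r,\varphi):=(\cM\ln|D|)(re^{i\varphi})$ is continuous, and subharmonic in $re^{i\varphi}$. By Lemma \ref{jensen},
$$(r\partial_r)^2m=\int\big((t\partial_t)^2\chi\big)(t)\,\ln|D(tre^{i\varphi})|\,\frac{dt}t=\cO(r^2),\qquad|\varphi|\leq\pi/4 .$$
Hence $\partial_\varphi^2m\geq-Cr^2$ in the sense of distributions, and so
\begin{equation}\label{convex}
m(r,\varphi)+m(r,-\varphi)\geq2m(r,0)-C\varphi^2r^2 .
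\end{equation}
On the other hand, \eqref{upper}, \eqref{nokink} and \eqref{lower} give
$$m(r,\pm\varphi)+N(-ire^{\pm i\varphi})\leq m(r,0)+C\varphi^2r^2+o(r^2).$$
Add these two inequalities and use \eqref{convex}. Since $N\geq0$, we obtain \eqref{main}.
\end{proof}

\section{Completeness of the resonant states}

\begin{thm}\label{thmC} {\bf Completeness.}
Let $\Omega\subset\R^2$ be a bounded open set with smooth boundary, and let $H$ be a Schr\"odinger or dielectric operator as in Section 1, satisfying \eqref{sign}. Then for every $r>0$, the spaces
$$\cE(\lambda)\quad\text{and}\quad\{\overline u;\ u\in\cE(\lambda)\},\qquad\lambda\in\res,\quad|\lambda|\geq r,$$
together span a dense subspace of $L^2(\Omega)$.
\end{thm}

We use the Phragm\'en--Lindel\"of principle in its usual subharmonic form. Consider a domain which, outside a compact set, lies in a sector of opening less than $\pi/p$. A subharmonic function on this domain which is at most $C(1+|\lambda|)^p$ is bounded by its supremum on the boundary. We also need the following version of a theorem of Carlson.

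\begin{lem}\label{carlson}
Let $v$ be upper semicontinuous on $\{\Re\lambda\geq0,\ |\lambda|\geq r\}$ and subharmonic inside, the value $-\infty$ being allowed. Suppose that $v\leq C|\lambda|$, and that $v\leq C-c|\lambda|$ on the imaginary axis, with $c>0$. Then $v\equiv-\infty$ in the interior.
\end{lem}

\begin{proof}
For $n\geq1$ put
$$v_n=v-\frac{2c}\pi\Re(\lambda\ln\lambda)+n\Re\Big(\lambda-\frac{r^2}\lambda\Big).$$
The last term vanishes on the boundary and is positive inside. On the imaginary axis, $\Re(\lambda\ln\lambda)=-\pi|\lambda|/2$. So $v_n\leq C'$ on the boundary, with $C'$ independent of $n$. Moreover, $v_n\to-\infty$ along the positive half-axis.

By the Phragm\'en--Lindel\"of principle in each quadrant, $v_n$ is bounded from above. It is therefore bounded by $C'$. Now let $n\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmC}]
Increasing $r$ only strengthens the statement, so we take $r$ large. The span is invariant under complex conjugation. It is therefore enough to show that a real $f\in L^2(\Omega)$ which is orthogonal to it must vanish. We may assume $\|f\|\leq1$.

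The Laurent coefficients of $R$ are equal to their transposes. Hence those of the singular parts annihilate $f$, at every resonance with $|\lambda|\geq r$. By Propositions \ref{reduc} and \ref{axis}, there is no pole on $-i[r,+\infty[$. Thus $u(\lambda):=R(\lambda)f$ is holomorphic near
$$\Sigma:=\{\Re\lambda\geq0,\ |\lambda|\geq r\}.$$
The function $U:=\cM\ln^+\|u\|$ is continuous on $\Sigma$, subharmonic inside, and $U\leq N$.

\smallskip
{\it Step 1: $U\leq C|\lambda|^2$ on $\Sigma$.} Outside the sector $|\arg\lambda|<\pi/8$, this follows from \eqref{phys} and Theorem \ref{thmR}. Inside that sector, $U=\cO(|\lambda|^3)$ by Proposition \ref{rough}. Its opening is less than $\pi/3$, so the Phragm\'en--Lindel\"of principle applies to $U-C\Re\lambda^2$.

\smallskip
{\it Step 2: $U\leq C|\lambda|$ on $\Sigma$.} By \eqref{phys}, $U$ is bounded on the part of $\Sigma$ which lies outside the closure of
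$$\Sigma_0:=\{|\lambda|>r,\ -\pi/2<\arg\lambda<\pi/4,\ \Im\lambda^2<1\}.$$
For $0<\varphi\leq\pi/8$, consider on $\Sigma_0$ the subharmonic function
$$U_\varphi:=U+C_1\varphi\,\Im\lambda^2-2\Re(e^{i\pi/4}\lambda).$$
On the ray $\arg\lambda=-\pi/2+\varphi$ we have $\Im\lambda^2=-|\lambda|^2\sin2\varphi$. By \eqref{main}, we can fix $C_1$, independent of $\varphi$, so that $U_\varphi$ is bounded from above on this ray. By \eqref{onaxis} and \eqref{phys}, $U_\varphi\leq C_2$ on $\partial\Sigma_0$, with $C_2$ independent of $\varphi$.

The ray cuts $\Sigma_0$ into two parts. Outside a compact set, each lies in a sector of opening less than $\pi/2$. By Step 1 and the Phragm\'en--Lindel\"of principle, $U_\varphi$ is bounded from above in both parts. Being bounded from above in $\Sigma_0$, it satisfies $U_\varphi\leq C_2$ there. Letting $\varphi\to0$, we get $U\leq C_2+2|\lambda|$ in $\Sigma_0$.

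\smallskip
{\it Step 3: $u(\lambda)$ is real for $\lambda>r$.} The function
$$a(\lambda):=u(\lambda)-\overline{u(\overline\lambda)}$$
is holomorphic near $\Sigma$. Since $f$ is real, \eqref{eq} shows that $(-\Delta+V-\lambda^2\rho)a=0$ in $\Omega$.

Let $\Omega'\Subset\Omega$ be open. By \eqref{onaxis} and \eqref{phys}, $\|a(\pm i\sigma)\|\leq e^{o(\sigma)}$. Applying \eqref{decay} with $W=V+\sigma^2\rho$, we obtain
$$\|a(\pm i\sigma)\|_{L^2(\Omega')}\leq Ce^{-c\sigma}$$
with $c>0$. By this and Step 2, $v=\cM\ln\|a\|_{L^2(\Omega')}$ satisfies the hypotheses of Lemma \ref{carlson}, so $v\equiv-\infty$. But the logarithm of the norm of a non-zero holomorphic function is integrable on segments. Hence $a(\lambda)$ vanishes on $\Omega'$ for all $\lambda$. As $\Omega'$ is arbitrary, $a\equiv0$.

\smallskip
{\it Step 4: $f=0$.} Extend $g=\rho^{-1}f$ by zero. For $\Im\lambda>0$,
$$\big\langle(H-\lambda^2)^{-1}g,g\big\rangle_{L^2(\rho\,dx)}=\int_\Omega u(\lambda)f\,dx .$$
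By Step 3 and Stone's formula, the spectral measure of $g$ vanishes on $]r^2,+\infty[$. Thus it has compact support.

Let ${\mathcal G}$ be the closed span of the vectors $H^ng$, $n\geq0$. Then $H$ restricts to a bounded self-adjoint operator on ${\mathcal G}$. Since $H$ is local, all the elements of ${\mathcal G}$ are supported in $\overline\Omega$. The unit ball of ${\mathcal G}$ is bounded in $H^2(\R^2)$, and is therefore compact in $L^2$. So ${\mathcal G}$ has finite dimension.

If $g\neq0$, then ${\mathcal G}$ contains a compactly supported eigenfunction of $H$. This contradicts the unique continuation theorem for the Laplacian with a bounded potential. Hence $f=0$.
\end{proof}

\begin{rems}
(i) Theorem \ref{thmC} asserts density. It does not say that the resonant states form a basis, or that a pole expansion converges. The system is in fact highly redundant, since $r$ is arbitrary.

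(ii) The dimension is used decisively in Step 2. In $\R^n$ the determinant has order $n$, and for $n\geq3$ a quadrant is too wide for the Phragm\'en--Lindel\"of principle. The problem for bodies of arbitrary shape in $\R^3$ is not settled here.

(iii) The smoothness of $\Gamma$ is needed for the calculus of Section 3. Domains with corners are not covered.
\end{rems}

\end{document}
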